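\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}
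\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Asymptotic Stability of Plane Toda $m$-solitons\\ in a $d$-dimensional Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Toda $m$-solitons of any amplitudes, moving as plane waves along the diagonal of the exponential lattice on $\Z^d$, $d\ge2$, are asymptotically stable under small perturbations of finite energy. No Lax pair is known for this lattice. We show that its linearization about a plane soliton is nevertheless mapped to the linearization about zero by a local B\"acklund transformation, which gives the transverse Floquet multipliers in closed form. We then treat the nonlinear problem by taking as unknowns the times at which each crest reaches each site.
\end{abstract}

\section{Introduction}

A solitary wave of a chain of oscillators often extends to a plane wave of a lattice of higher dimension. Whether that wave can be observed depends on its response to perturbations which vary along its crest. The stability theory for chains is well developed, but for Fermi--Pasta--Ulam (FPU) lattices of higher dimension the published results concern only the linearized equation and waves of small amplitude. In this paper we settle the nonlinear problem, at all amplitudes and in all dimensions, for the lattice
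\begin{equation}\label{eq:lat}
\ddot u=Le^{u},\qquad (Lg)_x=\frac1d\sum_{x'\sim x}(g_{x'}-g_x),\qquad x\in\Z^d,\quad d\ge2 .
\end{equation}
Here $x'\sim x$ runs over the $2d$ neighbors of $x$. Lattices of the form $\ddot u=LF(u)$ describe networks of inductors and nonlinear capacitors \cite{OPS,CKBR}. Equation \eqref{eq:lat} should not be confused with the integrable two-dimensional Toda equation, in which one space variable is continuous.

Put $n=x_1+\dots+x_d$ and $y=(x_2,\dots,x_d)$, and call the level sets of $n$ \emph{layers}. For functions of $n$ alone, \eqref{eq:lat} is the Toda chain \cite{Toda}. Given $\kappa>0$, let
\[
S=\sinh\kappa,\qquad C=\cosh\kappa,\qquad c=S/\kappa>1,
\]
\[
f(s)=S^2\sech^2(Ss),\qquad U=\log(1+f),\qquad \Pi(s)=\int_{-\infty}^s f .
\]
Then $U(t-n/c)$ is the \emph{plane soliton} of speed $c$. By a \emph{plane $m$-soliton} we mean a Toda $m$-soliton $u^*$ with parameters $\kappa_1>\dots>\kappa_m>0$, regarded as a solution of \eqref{eq:lat}. The only property of $u^*$ that we need is that it is bounded and that, for some $t_j\in\R$ and $\vartheta>0$,
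\begin{equation}\label{eq:res}
\sup_x\Big|u^*_x(t)-\sum_{j=1}^mU^j(t-\tau^{j,0}_x)\Big|\lesssim e^{-2\vartheta t}\quad(t\ge0),\qquad \tau^{j,0}_x=t_j+n/c_j .
\end{equation}
This is contained in \cite[Lemma 2.1]{BHW}. The index $j$ refers to the parameter $\kappa_j$.

We prove two theorems. Theorem \ref{thm:lin} determines the spectrum of the linearization about a plane soliton. Theorem \ref{thm:main} gives nonlinear stability of plane $m$-solitons.

\subsection{Hamiltonian Formulation}

Let $F(u)=e^u-1$ and $V(u)=e^u-1-u$. Write $(\nabla_kg)_x=g_{x+e_k}-g_x$ and $(\dv I)_x=d^{-1}\sum_k(I_{k,x}-I_{k,x-e_k})$, so that $L=\dv\nabla$. For $\bu=(u,I)$ we consider the system
\begin{equation}\label{eq:ham}
\dot\bu=X(\bu):=\big(\dv I,\ \nabla F(u)\big),
\end{equation}
which implies \eqref{eq:lat} and has the energy $\sum_x\big(V(u_x)+|I_x|^2/2d\big)$. Thus the energy space is $\ell^2(\Z^d)$, whose norm we denote by $\|\cdot\|$. If $\dot u=LP$ and $\dot P=F(u)$, then $(u,\nabla P)$ solves \eqref{eq:ham}.

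A perturbed crest changes both its speed and its direction. We therefore need the plane waves whose slowness vector $\sigma\in\R^d$ is close to $\sigma_0=(1,\dots,1)/c$.

\begin{lemma}[Oblique plane waves]\label{lem:plane}
For $\sigma$ near $\sigma_0$ there are even functions $U_\sigma(s)$, smooth in $(\sigma,s)$, with $U_{\sigma_0}=U$ and with all derivatives of order $\ge0$ bounded by multiples of $e^{-S|s|}$, such that $f_\sigma=F(U_\sigma)$ and $\Pi_\sigma=\int_{-\infty}^sf_\sigma$ satisfy
\begin{equation}\label{eq:prof}
U_\sigma'(s)=\frac1d\sum_{e\sim0}\big[\Pi_\sigma(s-\sigma\cdot e)-\Pi_\sigma(s)\big].
\end{equation}
\end{lemma}

The proof is in the Appendix. We put $\Psi_\sigma=(U_\sigma,\Pi_\sigma)$ and $\Psi=\Psi_{\sigma_0}$. For $\tau:\Z^d\to\R$ with $\nabla\tau$ near $\sigma_0$, the wave with \emph{arrival times} $\tau$ is
\[
\bU[\tau]_x(t)=\Big(U_\sigma(s),\ \big(\Pi_\sigma(s-\sigma_k)-\Pi_\sigma(s)\big)_{k=1}^d\Big),\qquad s=t-\tau_x,\quad\sigma=(\nabla\tau)_x .
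\]
It solves \eqref{eq:ham} when $\tau$ is affine.

\subsection{Main Results}

The linearization about the plane soliton, in the variables $(u,P)$, is
\begin{equation}\label{eq:lin}
\dot\rho=L\phi,\qquad\dot\phi=(1+f)\rho,\qquad f=f(t-n/c).
\end{equation}
On functions $e^{i\eta\cdot y}g_n$ with $\eta\in[-\pi,\pi]^{d-1}$, the operator $L$ acts as $\xi g_{n+1}+\bar\xi g_{n-1}-2g_n$, where
\[
\xi(\eta)=\frac1d\Big(1+\sum_{k=2}^de^{i\eta_k}\Big),\qquad\nu(\eta):=\sqrt{1-|\xi|^2}\asymp|\eta| .
\]
For the resulting system in $w=(\rho,\phi)$, define the Floquet operator $M(\eta):(w_n(0))_n\mapsto(w_{n+1}(1/c))_n$. We let it act on the space $\ell^2_\alpha$ with norm $\|e^{\alpha n/c}w_n\|_{\ell^2(\Z)}$.

\begin{theorem}\label{thm:lin}
Let $\kappa>0$, $0\le\alpha<2S$ and $r_\alpha=\exp\big([2\sinh(\alpha/2c)-\alpha]/c\big)$, so that $r_0=1$ and $r_\alpha<1$ for $\alpha>0$. The spectrum of $M(\eta)$ in $|z|>r_\alpha$ consists of eigenvalues which, counted with multiplicity, are among the two numbers
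\begin{equation}\label{eq:z}
z_\pm(\eta)=\frac{\bar\xi\,e^{\zeta_\pm/c}}{C\pm i\nu+\zeta_\pm},\qquad\zeta_\pm=\sqrt{S^2\pm2iC\nu},\quad\re\zeta_\pm>0 .
\end{equation}
We have $|z_\pm(\eta)|<1$ for every $\eta\ne0$. For small $\eta$,
\begin{equation}\label{eq:zexp}
1-|z_\pm|\gtrsim|\eta|^2,\qquad z_\pm=\frac{\bar\xi}{|\xi|}\Big(1\pm i\,\frac{\kappa\coth\kappa-1}{S}\,\nu+O(\nu^2)\Big),
\end{equation}
and both numbers are eigenvalues if $\alpha>0$.
\end{theorem}

So every ripple on the crest is damped, but long ripples travel far along it before they decay. For this reason the phases in the next theorem are functions on the lattice.

\begin{theorem}\label{thm:main}
Let $d\ge2$, let $\bu^*$ be a plane $m$-soliton, and let $c_0>1$. There are $\eps_*,K>0$ with the following property. If $\eps=\|\bu(0)-\bu^*(0)\|\le\eps_*$, then the solution $\bu$ of \eqref{eq:ham} exists for all $t\ge0$, and there are arrival times $\tau^j=\tau^{j,0}+\gamma^j$ with
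\[
\sup_n\sum_y|\nabla\gamma^j|^2+\sum_x|\nabla^2\gamma^j|^2\le K\eps^2,\qquad j=1,\dots,m,
\]
such that $\bv=\bu-\bu^*-\sum_j\big(\bU^j[\tau^j]-\bU^j[\tau^{j,0}]\big)$ satisfies
\[
\sup_{t\ge0}\|\bv(t)\|\le K\eps,\qquad\lim_{t\to\infty}\sum_{x:\,n\ge c_0t}|\bv_x(t)|^2=0 .
\]
Moreover,
\begin{equation}\label{eq:conv}
\lim_{t\to\infty}\ \sup_{x:\,n\ge c_0t}\Big|u_x(t)-\sum_{j=1}^mU^j(t-\tau^j_x)\Big|=0 .
\end{equation}
\end{theorem}

\begin{remark}
No weight is imposed on the perturbation, and the solitons may still have to overtake one another at $t=0$. The profiles in \eqref{eq:conv} are the unperturbed ones: in contrast with the chain, each soliton recovers its original amplitude exactly. We do not treat other directions of propagation, other nonlinearities, or solitons moving in opposite directions.
\end{remark}

For chains, asymptotic stability goes back to Friesecke and Pego \cite{FP}, who combined the weighted norms of \cite{PW} with the Floquet reduction that we also use. Mizumachi \cite{M09,M13} reached the energy space. We borrow from him the device of splitting off a small free solution and controlling it by a monotonicity estimate in the style of \cite{MM}. The idea of comparing two linearized Toda flows by a B\"acklund transformation is taken from Mizumachi and Pego \cite{MP} and from Benes, Hoffman and Wayne \cite{BHW}, who used it for the one-soliton and the $m$-soliton of the chain. Here we have no nonlinear transformation to differentiate, and we construct the linear one directly.

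In two-dimensional lattices, plane waves were constructed in \cite{FM,CH,CKBR}, and the KP-II approximation was justified on finite time intervals in \cite{HP}. The closest results to ours are two linear ones. Yamazaki \cite{Y} proved linear stability in weighted spaces for small line solitary waves of the square FPU lattice with nonlinear bonds, by approximation with KP-II. Mizumachi \cite{M25} proved it, by Darboux transformations, for the line soliton of the integrable two-dimensional Toda equation. Nonlinear stability is known for continuum models such as KP-II \cite{M15} and the Benney--Luke equation \cite{MS}, and the description of the crest by a damped wave equation with Burgers nonlinearity comes from those papers.

\section{Linear stability of the plane soliton}

We first map \eqref{eq:lin} to the same equation with $f=0$. Every eigenfunction of $M$ with $|z|>r_\alpha$ must then lie in the kernel of this map, and on the kernel the flow reduces to four ordinary differential equations. In Section \ref{sec:resolvent} we restate the result in the form needed for the nonlinear problem.

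\subsection{The B\"acklund transformation intertwines the linearized flows}

Let $(\cT_\pm g)_x=d^{-1}\sum_kg_{x\pm e_k}$, so that $L=\cT_++\cT_--2$, and let $T=\tanh(St-\kappa n)$. Define $\cB(t):(\rho,\phi)\mapsto(\rho^\flat,\phi^\flat)$ by
\begin{equation}\label{eq:BT}
\begin{aligned}
\rho^\flat&=L(2\phi-ST\rho)-C(\cT_--\cT_+)\rho,\\
\phi^\flat&=(2+f)\rho-ST\,L\phi-C(\cT_--\cT_+)\phi .
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:BT}
If $(\rho,\phi)$ solves \eqref{eq:lin}, then $\dot\rho^\flat=L\phi^\flat$ and $\dot\phi^\flat=\rho^\flat$.
\end{proposition}

\begin{proof}
We have $S\dot T=f$ and $\dot f=-2STf$. The first equation follows at once, because $L$ commutes with $\cT_\pm$. For the second, differentiation gives
\[
\dot\phi^\flat=2L\phi+2ST\rho-(C+ST)\,\cT_-\big[(1+f)\rho\big]+(C-ST)\,\cT_+\big[(1+f)\rho\big].
\]
With $\chi=St-\kappa n$ we have $C\pm ST=\cosh(\chi\pm\kappa)/\cosh\chi$ and $1+f=\cosh(\chi+\kappa)\cosh(\chi-\kappa)/\cosh^2\chi$. Hence $(C\pm ST_n)(1+f_{n\mp1})=C\pm ST_{n\mp1}$, and
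\[
\dot\phi^\flat=2L\phi+2ST\rho-\cT_-\big[(C+ST)\rho\big]+\cT_+\big[(C-ST)\rho\big]=\rho^\flat .\qedhere
\]
\end{proof}

\subsection{The kernel of the B\"acklund transformation carries the eigenvalues}

Fix $\eta$ and put $\mu=|\xi|$. If $\mu>0$, the substitution $w_n=(\bar\xi/\mu)^n\tilde w_n$ replaces $\xi$ by $\mu$ and extracts a factor $\bar\xi/\mu$ from $M$. So in this subsection we may assume $\xi=\mu\in[0,1]$.

Let $M_0$ be the Floquet operator for $f=0$. Its spectrum on $\ell^2_\alpha$ consists of the numbers $e^{\omega/c-p}$ with $\re p=\alpha/c$ and $\omega^2=2\mu\cosh p-2$. The set $\{\omega^2:|\re\omega|\le2\sinh(\alpha/2c)\}$ is convex, and it contains $-2$ and $2\cosh p-2=(2\sinh\frac p2)^2$. Hence $M_0$ has spectral radius at most $r_\alpha$. Since $f$ decays, $M-M_0$ is compact. Thus the spectrum of $M$ in $|z|>r_\alpha$ consists of isolated eigenvalues of finite multiplicity.

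\begin{lemma}\label{lem:ker}
Let $\cX$ be a finite sum of generalized eigenspaces of $M$ for eigenvalues in $|z|>r_\alpha$. Then the characteristic polynomial of $M|_\cX$ divides $(z-z_+)(z-z_-)$.
\end{lemma}

\begin{proof}
Proposition \ref{prop:BT} gives $\cB(0)M=M_0\cB(0)$. If $(M-z)^kw=0$ with $|z|>r_\alpha$, then $(M_0-z)^k\cB(0)w=0$, and so $\cB(0)w=0$. Therefore solutions with data in $\cX$ satisfy $\cB(t)w(t)=0$ for all $t$. If $\mu=0$, this says $2ST\rho-4\phi=(2+f)\rho+2ST\phi=0$, so $\cX=0$.

Let $\mu>0$. As $C\pm ST\ge e^{-\kappa}$, the equations $\rho^\flat_n=\phi^\flat_n=0$ can be solved for $w_{n+1}$ and also for $w_{n-1}$. Hence $\Xi=(w_0,w_1)\in\mathbb C^4$ determines $w$, and \eqref{eq:lin} becomes a system $\dot\Xi=A(t)\Xi$. Similarly, the vector $\Xi$ of the shifted solution $w_{n+1}(t+1/c)$ is $N(t)\Xi(t)$ for a matrix $N(t)$. As $t\to-\infty$, $A(t)$ and $N(t)$ converge to the matrices $A_\infty$ and $N_\infty$ obtained by putting $f=0$ and $T=-1$.

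The function $(\omega,1)e^{\omega t-pn}$ solves the limiting equations if
\[
\omega^2+2=2\mu\cosh p,\qquad2\omega+S\omega^2=2C\mu\sinh p .
\]
Let $\zeta$ be either square root of $S^2\pm2iC\nu$. Since $(C\pm i\nu)^2-\zeta^2=\mu^2$, we can define $q$ by
\begin{equation}\label{eq:q}
\mu\cosh q=C\pm i\nu,\qquad\mu\sinh q=\zeta .
\end{equation}
By the addition formulas, $\omega=S+\zeta$ and $p=\kappa+q$ satisfy both conditions. For $\mu<1$ we obtain four distinct eigenvalues $S+\zeta$ of $A_\infty$, and $N_\infty$ multiplies the corresponding eigenvectors by $e^{\omega/c-p}=e^{\zeta/c-q}$. Since $\re\zeta_\pm\ge S$, two of these eigenvalues have real part at least $2S$, and two have real part at most $0$. On the spectral subspace $\mathcal U_\infty$ of the first two, $N_\infty$ has characteristic polynomial $(z-z_+)(z-z_-)$. By continuity the last two statements also hold for $\mu=1$.

By the persistence of exponential dichotomies, the solutions of $\dot\Xi=A(t)\Xi$ which decay exponentially as $t\to-\infty$ span a plane $\mathcal U(t)$ that converges to $\mathcal U_\infty$, and they are $O(e^{St})$. Solutions with data in $\cX$ are of this kind, because $w_n(-k/c)=(M^{-k}w(0))_{n+k}$ and $r_\alpha\ge e^{-\alpha/c}$. So they span a subspace of $\mathcal U(t)$ which is invariant under $N(t)$ and on which $N(t)$ is similar to $M|_\cX$. Let $t\to-\infty$ along a sequence for which this subspace converges. The limit is an $N_\infty$-invariant subspace of $\mathcal U_\infty$ with the same characteristic polynomial.
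\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
The first assertion is Lemma \ref{lem:ker}. If $\mu=0$, then $z_\pm=0$. Otherwise take $\zeta=\zeta_\pm$ and $q=q_1+iq_2$ in \eqref{eq:q}. The real parts give $\mu\cosh q_1\cos q_2=C$ and $\re\zeta=C\tanh q_1$. Hence $q_1>0$, $\cosh q_1\ge C/\mu$, and
\[
\log|z_\pm|=\frac{\re\zeta}{c}-q_1=\big(\kappa\coth\kappa-q_1\coth q_1\big)\tanh q_1 .
\]
The function $q\coth q$ has positive derivative on $(0,\infty)$. So $|z_\pm|<1$ for $\mu<1$, and $1-|z_\pm|\gtrsim1-\mu$ for $\mu$ near $1$. The expansion in \eqref{eq:zexp} follows from \eqref{eq:z}.

Let $\alpha>0$ and $\eta=0$. The solutions $w^1=\partial_t[\Psi(t-n/c)]$ and $w^2=\partial_\kappa[\Psi(t-n/c)]$ lie in $\ell^2_\alpha$, and
\begin{equation}\label{eq:jordan}
Mw^1=w^1,\qquad Mw^2=w^2-\partial_\kappa(1/c)\,w^1,\qquad\partial_\kappa(1/c)\ne0 .
\end{equation}
Thus $1$ is a double eigenvalue. For small $\eta$ there are then two eigenvalues near $1$, and they must be $z_\pm$.
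\end{proof}

\subsection{The resolvent}\label{sec:resolvent}

From now on $a$, $b$ and $c_*$ are fixed numbers with
\begin{equation}\label{eq:const}
0<8a\le b\le S,\qquad e^a<c_*<c .
\end{equation}
Let $\cH^k=H^k(\R,e^{-2as}ds)^2$. If we use the local time $s=t-n/c$ at each site, then \eqref{eq:lin} becomes $\cL w=0$, where
\[
(\cL w)_x=\Big(\rho_x'-\frac1d\sum_{e\sim0}\big[\phi_{x+e}(\cdot-\sigma_0\cdot e)-\phi_x\big],\ \ \phi_x'-(1+f)\rho_x\Big).
\]
This operator commutes with all translations of $\Z^d$. On sequences $z^ne^{i\eta\cdot y}W(s)$ it acts by a symbol $\cL(\theta):\cH^1\to\cH^0$, which is analytic in $\theta=(z,\eta)$. We write
\[
\Omega=\{\theta:1\le|z|\le e^{a/c}\},\qquad\theta_0=(1,0),\qquad|\theta|=|z-1|+|\eta| .
\]
Fix a small $\eta_0>0$, and \emph{redefine} $z_\pm=\pm\frac12$ for $|\eta|>\eta_0$. By \eqref{eq:zexp}, for all $\eta$,
\begin{equation}\label{eq:zb}
|z_\pm-1|\lesssim|\eta|\lesssim|z_+-z_-|,\qquad1-|z_\pm|\gtrsim|\eta|^2 .
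\end{equation}
If $d=2$ we exchange the two labels for $\eta<0$. Then
\begin{equation}\label{eq:speeds}
z_\pm=1+i\varsigma_\pm\eta+O(\eta^2),\qquad\varsigma_+\ne\varsigma_- .
\end{equation}
Let $\cP(\theta)=(z-z_+)(z-z_-)$. On $\Omega$ both factors are $\gtrsim|\theta|^2$ in modulus and one of them is $\gtrsim|\theta|$, so $|\cP|\gtrsim|\theta|^3$. Finally, define functionals on $\cH^0$ by
\[
Y_\sigma(h_1,h_2)=\int_\R(f_\sigma h_1-U_\sigma'h_2)\,ds,\qquad Y=Y_{\sigma_0}.
\]

\begin{lemma}\label{lem:resolvent}
$\cL(\theta_0)$ is Fredholm of index zero, with kernel spanned by $\Psi'$. At all other points of $\Omega$ the operator $\cL(\theta)$ is invertible, and for some real constant $k_0$,
\begin{equation}\label{eq:pole}
\cP(\theta)\cL(\theta)^{-1}=-k_0\,\Psi'\,Y+O(|\theta|).
\end{equation}
\end{lemma}

\begin{proof}
Put $w_n(t)=z^nW(t-n/c)$ for $0\le t\le1/c$. This identifies $\cH^0$ with $L^2(0,1/c;\ell^2_\alpha)$, where $\alpha=a-c\log|z|\in[0,a]$. It turns $\cL(\theta)W=h$ into the inhomogeneous form of \eqref{eq:lin} with the boundary condition $w_{n+1}(1/c)=zw_n(0)$. By Duhamel's formula, solving this problem amounts to inverting $z-M(\eta)$ on $\ell^2_\alpha$, and $|z|>r_\alpha$. So Theorem \ref{thm:lin} and \eqref{eq:jordan} give all assertions except \eqref{eq:pole}. They also give $\|\cL(z,0)^{-1}\|\lesssim|z-1|^{-2}$ for $|z|=1$. Integration by parts shows that $Y\cL(\theta_0)=0$.

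By Lyapunov--Schmidt reduction, near $\theta_0$ we have $\cL^{-1}=D^{-1}Q_1+Q_2$ with $D,Q_1,Q_2$ analytic and $Q_1(\theta_0)=\Psi'Y$. The scalar function $D$ vanishes exactly where $\cL$ is not invertible. By the bound above, $D(\cdot,0)$ has a zero of order at most two at $z=1$.

For small $\eta\ne0$, take an eigenvector of $M(\eta)$ in $\ell^2_{a/2}$ for $z_\pm$, and write the corresponding solution as $z_\pm^nW(t-n/c)$. Then $W=O(e^{as/2})$ as $s\to\infty$. The proof of Lemma \ref{lem:ker} shows that $W=O(e^{Ss})$ as $s\to-\infty$. So $W\in\cH^1$, and $D(\cdot,\eta)$ vanishes at the two distinct points $z_\pm(\eta)$. By the Weierstrass preparation theorem, $D$ is $\cP$ times an analytic function without zeros. This gives \eqref{eq:pole} near $\theta_0$, and elsewhere it holds by compactness. The constant $k_0$ is real because $\cL$ is real.
\end{proof}

\section{Nonlinear Stability}

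We shall write the solution as a sum of $m$ modulated crests and a small radiation field. Section \ref{sec:rad} estimates the radiation. Sections \ref{sec:coord} and \ref{sec:mod} treat one crest moving through a given radiation field, for all times at once. Section \ref{sec:stab} joins the pieces by a fixed point argument.

In pointwise bounds, a quantity at $x$ stands for its maximum over the sites within distance two of $x$. For a field $I=(I_k)$ we write $I_{x,x+e_k}=-I_{x+e_k,x}=I_{k,x}$.

\subsection{Radiation}\label{sec:rad}

Call $\tau$ \emph{supersonic} if $|\nabla_k\tau|\le1/c_*$ everywhere, for all $k$. Put
\[
\|\bv\|_\tau^2=\sum_x\int_0^\infty e^{-a|t-\tau_x|}|\bv_x|^2dt,\qquad\|\bR\|_{\tau,+}^2=\sum_x\int_0^\infty e^{a|t-\tau_x|}|\bR_x|^2dt .
\]

\begin{lemma}\label{lem:rad}
Let $\tau^1,\dots,\tau^m$ be supersonic, let $\bR=\bR^0+\dots+\bR^m$, and suppose that
\[
\eps_1=\|\bv(0)\|+\int_0^\infty\|\bR^0\|\,dt+\sum_{l\ge1}\|\bR^l\|_{\tau^l,+}
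\]
is small. Then the solution of $\dot\bv=X(\bv)+\bR$ is global, and $\sup_t\|\bv(t)\|+\|\bv\|_\tau\lesssim\eps_1$ uniformly over supersonic $\tau$. If $c_0>c_*$, then $\sum_{n\ge c_0t}|\bv_x(t)|^2\to0$.
\end{lemma}

\begin{proof}
Let $\bv=(v,I)$ and $H_x=V(v_x)+\frac1{4d}\sum_{x'\sim x}I_{xx'}^2$. For bounded weights $\psi_x$,
\[
\sum_x\psi_x\dot H_x=\frac1{2d}\sum_x\sum_{x'\sim x}(\psi_x-\psi_{x'})F(v_x)I_{xx'}+O\Big(\sum_x|\bv_x||\bR_x|\Big).
\]
Also $\frac1{2d}\sum_{x'}|F(v_x)I_{xx'}|\le(1+O(|v_x|))H_x$. Take $\psi_x=\psi(\tau_x-t)$, where $\psi(s)=\int_{-\infty}^se^{-a|s'|}ds'$. Then $|\psi_x-\psi_{x'}|\le(e^a/c_*)\psi'(\tau_x-t)$, and $e^a/c_*<1$. So, for some $k>0$ and as long as $\bv$ is small,
\begin{equation}\label{eq:virial}
\frac d{dt}\sum_x\psi_xH_x+k\sum_xe^{-a|t-\tau_x|}H_x\lesssim\sum_x|\bv_x||\bR_x| .
\end{equation}
The derivative of $\sum_xH_x$ has the same upper bound. Let $N$ be $\sup_t\|\bv\|+\sup_\tau\|\bv\|_\tau$, computed on a finite time interval. The time integral of the right side of \eqref{eq:virial} is at most $N\eps_1$. Hence $N^2\lesssim\eps_1^2+N\eps_1$, and the first claim follows by continuity.

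For the second claim, integrate \eqref{eq:virial} from a time $t_1$ with $\tau=(n-n_1)/c_*$. The integral of the right side is small if $t_1$ is large, and the initial term is then small if $n_1$ is large. On $\{n\ge c_0t\}$ the weight tends to $\psi(\infty)>0$.
\end{proof}

\subsection{$(\gamma,w)$ Coordinates}\label{sec:coord}

If $\beta$ and $\beta+r$ both solve the lattice equation, then formally
\begin{equation}\label{eq:r}
\dot r=LP,\qquad\dot P=e^\beta F(r).
\end{equation}
We study \eqref{eq:r} for $t\in\R$, with a given $\beta$ that vanishes for $t<0$. Let $\tau^0_x=t_0+n/c$; no constant below depends on $t_0$. We look for a solution of the form
\begin{equation}\label{eq:ansatz}
(r,P)_x(t)=(\Psi_{\sigma(x)}+w_x)(t-\tau_x),\qquad\tau=\tau^0+\gamma,\quad\sigma(x)=(\nabla\tau)_x,\quad w_x=(\rho_x,\phi_x).
\end{equation}
We measure $w_x$ in $\cH^1$ and residuals in $\cH^0$, and write $|\cdot|$ for these norms. Let $\|g\|_*=\|e^{-a\tau^0}g\|$, and let $\|\cdot\|_{p,2}$ be the norm of $\ell^p_n\ell^2_y$. Define
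\[
\langle\gamma\rangle=\|\nabla\gamma\|_{\infty,2}+\|\nabla^2\gamma\|,\qquad
\cK(\lambda)=\big\{(\gamma,w):\langle\gamma\rangle+\|\gamma\|_*+\|w\|+\|w\|_*\le\lambda\big\}.
\]

Let $(\gamma,w)\in\cK(\lambda)$ with $\lambda$ small. Then $\tau$ is supersonic. The Gagliardo--Nirenberg inequalities on each layer give
\begin{equation}\label{eq:GN}
\|\nabla\gamma\|_{\ell^6}\lesssim\langle\gamma\rangle,\qquad\text{and}\qquad\|\nabla\gamma\|_{\ell^4}\lesssim\langle\gamma\rangle\ \text{ if }d\ge3 .
\end{equation}
The $\ell^2$ norm of $\gamma$ on a layer is at most $\lambda e^{a\tau^0}$, and it changes by at most $\lambda$ from one layer to the next. Hence
\begin{equation}\label{eq:gamma}
\|\gamma\|_{\ell^2_y}\lesssim\lambda\big(1+\max(\tau^0,0)\big),\qquad|t-\tau_x|\ge\tfrac12|t-\tau^0_x|-O(\lambda(1+t))\quad(t\ge0).
\end{equation}
Moreover $|w_x(s)|\lesssim e^{as}|w_x|$ and $|\Psi_\sigma'(s)|+|\partial_\sigma\Psi_\sigma(s)|\lesssim e^{as}$. Using the norm $\|\cdot\|_*$ where $\tau^0\le0$, and $\tau\ge\frac12\tau^0-1$ elsewhere, we obtain for all $t\in\R$
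\begin{equation}\label{eq:flat}
\|w(t-\tau)\|+\|\Psi_\sigma(t-\tau)-\Psi(t-\tau^0)\|+\|(\bU[\tau]-\bU[\tau^0])(t)\|\lesssim\lambda e^{at}.
\end{equation}

Let $\delta>0$ be small, and let $[\rho]_\delta=\max(-\delta,\min(\delta,\rho))$. Implicit constants do not depend on $\delta$. Where $|\rho|\le\delta$, equation \eqref{eq:r} is equivalent to $\cE=(\cE^1,\cE^2)=0$, with
\begin{align*}
\cE^1_x&=\rho_x'-\frac1d\sum_{x'\sim x}\big[\phi_{x'}(s+\tau_x-\tau_{x'})-\phi_x\big]-\Gamma_x,\\
\cE^2_x&=\phi_x'-e^{U_\sigma}\rho_x-F(\beta_x)f_\sigma-e^{U_\sigma}\big[F(\beta_x)\rho_x+e^{\beta_x}V([\rho_x]_\delta)\big],\\
\Gamma_x&=\frac1d\sum_{x'\sim x}\big[\Pi_{\sigma(x')}(s+\tau_x-\tau_{x'})-\Pi_\sigma(s+\sigma\cdot(x-x'))\big].
\end{align*}
Here $\sigma=\sigma(x)$ and $\beta_x=\beta_x(\tau_x+s)$. The weighted norm in $\cK(\lambda)$ fixes the initial data of solutions.

\begin{lemma}\label{lem:causal}
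Let $\lambda\ll\delta$. If $(\gamma,w)\in\cK(\lambda)$ and $\cE=0$, then $(r,P)=\Psi(t-\tau^0)$ for $t\le0$.
\end{lemma}

\begin{proof}
By \eqref{eq:flat}, for $t\le0$ the cutoff is inactive and $g=(r,P)-\Psi(t-\tau^0)$ satisfies $\|g(t)\|\lesssim\lambda e^{at}$. It solves \eqref{eq:lin} up to an error $O(|g|^2)$. By Theorem \ref{thm:lin} with $\alpha=0$, each $M(\eta)$ has spectral radius at most one, and $M(\eta)$ is continuous in $\eta$. So the propagator of \eqref{eq:lin} on $\ell^2$ is $O(e^{a(t-t')/4})$ for $t\ge t'$. Gronwall's inequality gives $\|g(t)\|\lesssim e^{a(t-t')/2}\lambda e^{at'}$, which tends to $0$ as $t'\to-\infty$.
\end{proof}

\subsection{Modulation Equations}\label{sec:mod}

The linearization of $\cE$ at $\gamma=w=\beta=0$ is $\cL(w+Z\gamma)$, where
\[
Z\gamma=-\gamma\,\Psi'+\nabla\gamma\cdot\partial_\sigma\Psi_\sigma|_{\sigma_0}.
\]
Each term of $\Gamma_x$ is a smooth function of $(\sigma(x),\sigma(x'))$ which vanishes when $\sigma(x)=\sigma(x')$. Hence the symbol of $\cL Z$ is $O(|\theta|^2)$, and $\Gamma$ differs from its linear part by $O(|\nabla\gamma||\nabla^2\gamma|)$.

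By \eqref{eq:pole}, the component of a residual which is seen by $Y$ is divided by $\cP$, which can be as small as $|\theta|^3$. So we need this component to be nearly a divergence. This is true if the equation at $x$ is tested against $Y_{\sigma(x)}$. Choose a real $h_0\in\cH^0$ with $Yh_0=1$, and let $A_\sigma=1+h_0(Y_\sigma-Y)$. Then $A_\sigma$ is invertible and $YA_\sigma=Y_\sigma$. The equation $\cE=0$ is equivalent to
\begin{equation}\label{eq:h}
\cL(w+Z\gamma)=h,\qquad\text{where}\quad h_x:=\cL(w+Z\gamma)_x-A_{\sigma(x)}\cE_x .
\end{equation}

For scalar $g$, let $\|g\|_\cY=\inf\{\|g_0\|+\|g_1\|_{1,2}:g=\dv g_0+g_1\}$. We say that $\beta$ is a \emph{background of size} $\eps_0$ for $\tau$ if $\beta=0$ for $t<0$, and for $t\ge0$ there is a solution $\bv=(\beta,I)$ of $\dot\bv=X(\bv)+\bR$ with
\begin{equation}\label{eq:bg}
\sup_t\|\bv(t)\|+\|\bv\|_\tau+\Big\|\int_0^\infty e^{-b|t-\tau_x|}|\bR_x|\,dt\Big\|_{1,2}\le\eps_0 .
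\end{equation}

\begin{proposition}\label{prop:h}
There is a quadratic form $G:\R^d\to\R^d$ with the following property. If $\lambda$ and $\eps_0$ are small, $(\gamma,w)\in\cK(\lambda)$, and $\beta$ is a background of size $\eps_0$, then
\[
\|h\|+\|h\|_*\lesssim\eps_0+(\delta+\lambda)\lambda,\qquad\|Yh-\dv G(\nabla\gamma)\|_\cY\lesssim\eps_0+\lambda^2 .
\]
\end{proposition}

\begin{proof}
Let $N_x^2=\int_0^\infty e^{-a|t-\tau_x|}|\bv_x|^2dt$, so that $\|N\|\le\eps_0$. Translation by a bounded amount $s_0$ changes an element of $\cH^1$ by $O(|s_0|)$ times its norm in $\cH^0$. Therefore
\[
|h_x|\lesssim|\nabla\gamma|\big(|\nabla^2\gamma|+|w_x|\big)+(\eps_0+\delta)|w_x|+|F(\beta_x)f_\sigma| .
\]
The last term is $O(N_x)$. Where $\tau^0_x\le0$ it is even $O(e^{a\tau^0_x}N_x)$, since $\beta_x$ vanishes for $s<-\tau_x$. This proves the first estimate.

For the second, note that $-Yh$ is $Y_\sigma\cE$ minus its linear part in $(\gamma,w)$. We use the following observation: for any function $B_{xx'}$ of directed edges,
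\begin{equation}\label{eq:edge}
\frac1d\sum_{x'\sim x}B_{xx'}=\dv\big((B_{x,x+e_k})_k\big)+\frac1d\sum_k\big(B_{x,x-e_k}+B_{x-e_k,x}\big).
\end{equation}
Call $B_{xx'}+B_{x'x}$ the symmetric part of $B$. We split $Y_\sigma\cE$ into four terms.

\emph{(i) The terms linear in $w$ that do not contain $\beta$.} Integrate by parts, using $f_\sigma'=e^{U_\sigma}U_\sigma'$ and the derivative of \eqref{eq:prof}. The result has the form \eqref{eq:edge} with
\[
B_{xx'}=\int\big[f_\sigma(s+\sigma\cdot(x-x'))\,\phi_x(s)-f_\sigma(s+\tau_{x'}-\tau_x)\,\phi_{x'}(s)\big]ds .
\]
The symmetric part vanishes when $\sigma(x)=\sigma(x')$, so it is $O(|\nabla^2\gamma||w|)$. Also, $B$ differs from its value at $\gamma=0$ by $O(|\nabla\gamma||w|)$. After the linear part is removed, this term is $O(\lambda^2)$ in $\cY$.

\emph{(ii) The term $-\int f_\sigma\Gamma_x$.} Let $\Pi^x(t)=\Pi_{\sigma(x)}(t-\tau_x)$. By \eqref{eq:prof} and $\int f_\sigma U_\sigma'=0$, this term has the form \eqref{eq:edge} with $B_{xx'}=-\int\dot\Pi^x(\Pi^{x'}-\Pi^x)\,dt$. The symmetric part is
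\[
\tfrac12\big(\Pi^{x'}(\infty)-\Pi^x(\infty)\big)^2=O(|\nabla^2\gamma|^2).
\]
The quantity $B_{x,x+e_k}$ is a smooth function of $\sigma(x)$ and $\sigma(x+e_k)$. So it is the sum of a constant, a linear term, a quadratic form $-G_k((\nabla\gamma)_x)$, and an error $O(|\nabla\gamma||\nabla^2\gamma|+|\nabla\gamma|^3)$. This defines $G$. By \eqref{eq:GN}, the error is $O(\lambda^2)$ in $\ell^2$.

\emph{(iii) The term $\int U_\sigma'f_\sigma F(\beta_x)$.} Since $U_\sigma'f_\sigma=f_\sigma'-U_\sigma'$, it equals $\int_0^\infty(f_\sigma'-U_\sigma')(t-\tau_x)\beta_x\,dt+O(N_x^2)$. Call an error \emph{harmless} if it is bounded by a multiple of
\[
N_x^2+N_x|\nabla^2\gamma|+e^{-b|\tau_x|}|\bv_x(0)|+\int_0^\infty e^{-b|t-\tau_x|}|\bR_x|\,dt .
\]
By \eqref{eq:gamma} and \eqref{eq:bg}, such errors are $O(\eps_0)$ in $\|\cdot\|_{1,2}$. Integrate the term with $f_\sigma'$ by parts, using $\dot\beta=\dv I+O(|\bR|)$, and apply \eqref{eq:prof} to the other term. Up to harmless errors we obtain \eqref{eq:edge} with
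\[
B_{xx'}=-\int_0^\infty\big[\dot\Pi^xI_{xx'}+D_{xx'}\beta_x\big]dt,\qquad D_{xx'}=\Pi^x\big(t+\sigma(x)\cdot(x-x')\big)-\Pi^x(t).
\]
Both $\dot\Pi^x$ and $D_{xx'}$, and their derivatives in $\sigma$ and $t$, are $O(e^{-b|t-\tau_x|})$. Hence $B_{xx'}=O(N_x)$. If $\sigma(x)=\sigma(x')$, then $D_{xx'}=\Pi^{x'}-\Pi^x$, and the symmetric part is
\[
\int_0^\infty\big[\dot D_{xx'}I_{xx'}+D_{xx'}(\beta_{x'}-\beta_x)\big]dt .
\]
This is harmless, because $\dot I_{xx'}=\beta_{x'}-\beta_x+O(\beta^2+|\bR|)$. If $\sigma(x)\ne\sigma(x')$, there is a further error $O(N_x|\nabla^2\gamma|)$. So this term is $O(\eps_0)$ in $\cY$.

\emph{(iv) The remaining terms.} They are $O(N_x|w_x|+|w_x|^2)$, hence $O(\eps_0\lambda+\lambda^2)$ in $\ell^1$.
\end{proof}

We use the same letter for a symbol and for its Fourier multiplier. Suppose that a symbol is bounded on $\Omega$ and analytic in $z$ for each $\eta\ne0$. By Plancherel's theorem on the circles $|z|=1$ and $|z|=e^{a/c}$, it defines bounded operators for $\|\cdot\|$ and for $\|\cdot\|_*$. By Cauchy's theorem they agree when both norms are finite.

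If $d\ge3$, then $\|\dv G(\nabla\gamma)\|_\cY\lesssim\lambda^2$ by \eqref{eq:GN}, and we put $\cG=0$. If $d=2$ this term must be kept, and we put $\cG(\gamma)=k_0\dv G([\nabla\gamma]_\delta)$.

\begin{lemma}[The equation of the crest]\label{lem:crest}
Let $\delta$ be small, and let $g$ be real with $\|g\|_*<\infty$. Then
\[
\cP\gamma=\cG(\gamma)+g
\]
has a unique solution with $\|\gamma\|_*<\infty$, and $\|\gamma\|_*\lesssim\|g\|_*$. If $\|g\|_\cY\ll\delta$, then $\langle\gamma\rangle\lesssim\|g\|_\cY$.
\end{lemma}

\begin{proof}
In the norm $\|\cdot\|_*$ the real operator $\cP$ is invertible and $\cG$ has Lipschitz constant $O(\delta)$. This gives the first claim.

Let $E$ be the shift $n\mapsto n+1$, let $\partial$ be the difference gradient in $y$, and put $v_\pm=(E-z_\mp)\gamma$. Then
\begin{equation}\label{eq:v}
v_\pm(n+1)=z_\pm v_\pm(n)+R(n),\qquad R=\cG(\gamma)+g .
\end{equation}
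We have $v_+-v_-=(z_+-z_-)\gamma$ and $(E-1)\gamma=v_++(z_--1)\gamma$. So by \eqref{eq:zb}, $\nabla\gamma(n)$ is obtained from $v(n)$ by a bounded multiplier in $y$. If $d=2$, this multiplier is a constant matrix plus $O(\eta)$. With norms and inner products in $\ell^2_y$, let
\[
\Lambda_N^2=\sup_{n\le N}\|v(n)\|^2+\sum_{n\le N}\big(\|\partial v(n)\|^2+\|v(n)-v(n-1)\|^2\big).
\]
Then $\Lambda_N\to0$ as $N\to-\infty$, and $\Lambda_N\lesssim\Lambda_{N-1}+\|g\|_\cY$. Also $\langle\gamma\rangle\lesssim\sup_N\Lambda_N$. By induction on $N$ it suffices to prove that, whenever $\Lambda_N\ll\delta$,
\begin{equation}\label{eq:boot}
\Lambda_N^2\lesssim\|g\|_\cY^2+\|g\|_\cY\Lambda_N+\Lambda_N^3 .
\end{equation}
In this situation the cutoff in $\cG$ is inactive for $n\le N$.

By \eqref{eq:zb} and \eqref{eq:v}, for some $k>0$,
\[
\|v_\pm(n+1)\|^2-\|v_\pm(n)\|^2+k\|\partial v_\pm(n)\|^2\le2\re\big(v_\pm(n),R(n)\big)+O(\|R(n)\|^2),
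\]
and $\|v(n+1)-v(n)\|\lesssim\|\partial v(n)\|+\|R(n)\|$. Sum over $n<N'$, where $N'\le N$. The sum of $\|R\|^2$ is $O(\|g\|_\cY^2+\Lambda_N^4)$. By summation by parts, the sum of $(v_\pm,g)$ is $O(\|g\|_\cY\Lambda_N)$. This proves \eqref{eq:boot} for $d\ge3$.

Let $d=2$. Below, $\sum$ runs over $n<N'$ and $y\in\Z$, and $\equiv$ means equality up to $O(\Lambda_N^3+\|g\|_\cY\Lambda_N^2)$. The function $G(\nabla\gamma)$ is a quadratic form in $v$ plus an error which is $O(\Lambda_N^2)$ in $\ell^2$. So it remains to show that $\sum q(v)Dv_\pm\equiv0$ for every quadratic form $q$ and for $D=\partial$ or $E-1$.

Modulo $\equiv$, shifts of the factors are immaterial, the Leibniz rule holds, and $\sum D(\text{cubic in }v)$ vanishes. Indeed the errors are $O(\sum|v||Dv|^2)$ or boundary terms. We may also replace $(E-1)v_\pm$ by $\varsigma_\pm\partial v_\pm$. By \eqref{eq:speeds} and \eqref{eq:v}, the difference is $O(\eta^2)v_\pm+g+\cG$. The first two terms are handled by summation by parts. The third contributes $\sum|v|^2|\nabla\gamma||\nabla^2\gamma|\lesssim\Lambda_N^4$, by the $\ell^6$ inequality used in \eqref{eq:GN}.

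Only $\sum v_+^2\partial v_-$ and $\sum v_-^2\partial v_+$ are left. For the first,
\[
0\equiv\sum(E-1)(v_+^2v_-)\equiv\varsigma_+\sum\partial(v_+^2)\,v_-+\varsigma_-\sum v_+^2\partial v_-\equiv(\varsigma_--\varsigma_+)\sum v_+^2\partial v_- ,
\]
and $\varsigma_+\ne\varsigma_-$. The second is treated in the same way.
\end{proof}

We now write \eqref{eq:h} as a fixed point problem. Let $\pi_0(\rho,\phi)=-\int U'\rho\big/\int(U')^2$. Since $U_\sigma$ is even, $\pi_0Z=1$. By Lemma \ref{lem:resolvent}, the restriction of $\cL(\theta_0)$ to $\ker\pi_0$ has a bounded real left inverse $Q$. Define the symbols
\[
\cN=\cP\,\pi_0\cL^{-1},\qquad Q_0=\cL^{-1}-(Z-Q\cL Z)\,\pi_0\cL^{-1}.
\]
By \eqref{eq:pole}, $\cN=k_0Y+O(|\theta|)$ on $\Omega$.

The symbol $Q_0:\cH^0\to\cH^1$ is also bounded on $\Omega$. To see this, fix $\theta$ near $\theta_0$ and write $\cL^{-1}h=w+Z\gamma$ with $\gamma=\pi_0\cL^{-1}h$. Then $\pi_0w=0$ and $|\gamma|\lesssim|\theta|^{-3}|h|$, and
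\[
Q_0h=w+Q\cL Z\gamma=Qh+Q\big(\cL(\theta_0)-\cL(\theta)\big)w .
\]
Since $\cL Z=O(|\theta|^2)$, this gives first $|w|\lesssim|\theta|^{-1}|h|$ and then $|Q_0h|\lesssim|h|$.

Given $(\gamma,w)$ and $\beta$, compute $h$, and define $\Phi(\gamma,w;\beta)=(\tilde\gamma,\tilde w)$ by
\begin{equation}\label{eq:Phi}
\cP\tilde\gamma=\cG(\tilde\gamma)+\big(\cN h-\cG(\gamma)\big),\qquad\tilde w=Q_0h-Q\cL Z\tilde\gamma .
\end{equation}

\begin{proposition}\label{prop:Phi}
There are $\delta>0$ and $K_0$ such that the following holds for all small $\lambda$. If $(\gamma,w)\in\cK(\lambda)$ and $\beta$ is a background of size $\lambda/K_0$, then $\Phi(\gamma,w;\beta)\in\cK(\lambda)$. If $\Phi(\gamma,w;\beta)=(\gamma,w)$, then $\cE=0$.
\end{proposition}

\begin{proof}
A symbol which is $O(|\theta|)$ on $|z|=1$ maps $\ell^2$ into $\dv\ell^2$. So by Proposition \ref{prop:h}, $\cN h-\cG(\gamma)$ is $O(\eps_0+(\delta+\lambda)\lambda)$ both in $\cY$ and in $\|\cdot\|_*$, where $\eps_0=\lambda/K_0$. By Lemma \ref{lem:crest}, the same bound holds for $\langle\tilde\gamma\rangle+\|\tilde\gamma\|_*$, and therefore for $\|\tilde w\|+\|\tilde w\|_*$. Now choose $\delta$ small, $K_0$ large, and $\lambda\ll\delta$. At a fixed point $\gamma=\pi_0\cL^{-1}h$, so $w+Z\gamma=\cL^{-1}h$, which is \eqref{eq:h}.
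\end{proof}

\subsection{Stability estimates}\label{sec:stab}

We return to the $m$-soliton. Choose $a,b,c_*$ so that \eqref{eq:const} holds for every $\kappa_j$, and so that $c_*<c_0$ and $8c_1a\le b$. Choose $\delta$ and $K_0$ suitable for every $\kappa_j$.

Let $t_*\ge1$ be a large time, to be fixed below. By Gronwall's inequality the perturbation grows by at most a fixed factor on $[0,t_*]$. \emph{We move the origin of time to $t_*$}, shift the $\tau^{j,0}$ accordingly, and now write $\eps$ for the size of the perturbation at the new origin. Until $t_*$ is fixed, implicit constants do not depend on it. Put $\lambda_j=K_1^j\eps$ with $K_1$ large, and let $(\gamma^j,w^j)\in\cK^j(\lambda_j)$ for $j=1,\dots,m$.

For $l<j$ we have
\[
t-\tau^{j,0}=\frac{c_l}{c_j}(t-\tau^{l,0})-\frac{c_l-c_j}{c_j}(t+t_*)+O(1).
\]
By \eqref{eq:gamma}, $|\gamma^j|\lesssim\lambda_j(1+t+|t-\tau^{j,0}|)$ for $t\ge0$. So, after decreasing $\vartheta$ and for small $\lambda_m$,
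\begin{equation}\label{eq:sep}
e^{-\frac b2|t-\tau^l|}\,e^{a(t-\tau^j)}\lesssim e^{-2\vartheta(t+t_*)},\qquad l<j,\quad t\ge0 .
\end{equation}
The same bound then holds with $e^{-a|t-\tau^j|}$ as the second factor.

Write $\bar\bu^j=\bU^j[\tau^j]$ and $\bu^{j,0}=\bU^j[\tau^{j,0}]$, with first components $\bar u^j$ and $u^{j,0}$. Regard $\rho^j_x$ as a function of $t=\tau^j_x+s$. The interaction between the crests will be carried by one more unknown $J$, with
\begin{equation}\label{eq:J}
\|J(t)\|\le\eps e^{-\vartheta t},\qquad t\ge0 .
\end{equation}
For $j=0,\dots,m$ in turn, define $\bv^j=(v^j,I^j)$ on $t\ge0$ by
\begin{equation}\label{eq:vj}
\dot\bv^j=X(\bv^j)+(0,\nabla J)+\sum_{l=1}^j\bR^l,\qquad\bv^j(0)=\Big[\bu-\bu^*-\sum_{l=1}^j(\bar\bu^l-\bu^{l,0})\Big](0),
\end{equation}
where
\[
\bR^l=X(\bar\bu^l)-\partial_t\bar\bu^l+\Big(0,\nabla\big[F(\bar u^l)\,F(v^{l-1}+[\rho^l]_\delta)\big]\Big).
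\]
Extend $v^j$ by zero to $t<0$. Let $\varpi=u^*-\sum_lu^{l,0}$ and $\Theta(u^1,\dots,u^m)=F(\varpi+\sum_lu^l)-\sum_lF(u^l)$. We define a map of all the unknowns by
\begin{equation}\label{eq:map}
\begin{aligned}
(\tilde\gamma^j,\tilde w^j)&=\Phi^j(\gamma^j,w^j;v^{j-1}),\\
\tilde J&=e^{v^m}\Theta(\bar u^1,\dots,\bar u^m)-\Theta(u^{1,0},\dots,u^{m,0})+\sum_lF(\bar u^l)\,e^{v^l}F\Big(\sum_{j>l}[\rho^j]_\delta\Big).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:fix}
If $K_1$ and then $t_*$ are large, and $\eps$ is small, the map \eqref{eq:map} has a fixed point. There Lemma \ref{lem:rad} applies to each $\bv^j$, with $\eps_1\lesssim\lambda_j$.
\end{lemma}

\begin{proof}
Since $\bU[\tau]$ is a solution for affine $\tau$,
\begin{equation}\label{eq:R}
|\bR^l|\lesssim e^{-b|t-\tau^l|}\big(|\nabla^2\gamma^l|+|v^{l-1}|+e^{a(t-\tau^l)}|w^l|\big).
\end{equation}
Hence $\|\bR^l\|_{\tau^l,+}\lesssim\lambda_l+\|\bv^{l-1}\|_{\tau^l}$. By \eqref{eq:flat} and induction on $j$, Lemma \ref{lem:rad} applies to $\bv^j$ with $\eps_1\lesssim\lambda_j$.

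By \eqref{eq:sep}, \eqref{eq:J} and \eqref{eq:R}, the forcing term of $\bv^{j-1}$, multiplied by $e^{-a|t-\tau^j|}$, is $O(\lambda_{j-1}e^{-\vartheta t})$ in $\ell^2$. By \eqref{eq:gamma}, the maxima of $e^{-(b-a)|t-\tau^j|}$ on the layers have sum $\lesssim e^{O(\lambda_j)t}$. So $v^{j-1}$ is a background of size $O(\lambda_{j-1})$ for $\tau^j$. If $K_1$ is large, Proposition \ref{prop:Phi} gives $(\tilde\gamma^j,\tilde w^j)\in\cK^j(\lambda_j)$.

Next we estimate $\tilde J$. We have
\[
|\Theta|\lesssim|\varpi|+\sum_{j\ne l}|u^ju^l|,\qquad|\partial_l\Theta|\lesssim|\varpi|+\sum_{j:\,j\ne l}|u^j| .
\]
By \eqref{eq:res} and \eqref{eq:sep}, both $F(v^m)\Theta(\bar u^1,\dots,\bar u^m)$ and the last sum in \eqref{eq:map} are $O(\lambda_me^{-2\vartheta(t+t_*)})$ in $\ell^2$. To estimate the difference of the two values of $\Theta$, differentiate along the segment from $0$ to $(\gamma^1,\dots,\gamma^m)$. On this segment \eqref{eq:gamma} and \eqref{eq:sep} still hold. So the derivative is bounded by a multiple of
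\[
e^{-2\vartheta(t+t_*)}e^{O(\lambda_m)t}\sum_l\big(|\gamma^l|+|\nabla\gamma^l|\big)e^{-\frac b4|t-\tau^{l,0}|},
\]
and the last sum is $O(\lambda_m(1+t))$ in $\ell^2$. Altogether $\|\tilde J(t)\|\lesssim K_1^m\eps\,e^{-\vartheta(t+t_*)}$. We fix $t_*$ so large that $\tilde J$ satisfies \eqref{eq:J}.

The unknowns range over a closed bounded convex subset of a separable Hilbert space, so by the Schauder--Tychonoff theorem it remains to check weak sequential continuity. Let the unknowns converge weakly. Then each $\gamma^j_x$ converges, and each $w^j_x$ converges weakly in $\cH^1$ and locally uniformly. By the Arzel\`a--Ascoli theorem and uniqueness for \eqref{eq:vj} in $\ell^2$, each $\bv^j_x$ converges locally uniformly to the solution for the limiting data. Hence $\tilde J$ and the residuals $h$ converge weakly at each site, and, being bounded, they converge weakly. The multipliers in \eqref{eq:Phi} are weakly continuous. Every weak limit point of $\tilde\gamma^j$ therefore solves the limiting equation, whose solution is unique by Lemma \ref{lem:crest}. So $\tilde\gamma^j$ and $\tilde w^j$ converge weakly to the right limits.
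\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the fixed point of Lemma \ref{lem:fix}. Define $(r^j,P^j)$ by \eqref{eq:ansatz}, and put $\boldsymbol\rho^j=(r^j,\nabla P^j)-\bar\bu^j$. Its first component is $\rho^j$. By \eqref{eq:flat} and the equation $\cE=0$, it is continuous in $t$ with values in $\ell^2$. By Lemma \ref{lem:causal}, $\boldsymbol\rho^j(0)=(\bu^{j,0}-\bar\bu^j)(0)$.

As long as $|\rho^j|\le\delta$, equation \eqref{eq:r} holds with $\beta=v^{j-1}$. The identity
\[
F(\beta)+e^\beta F(\bar u+\rho)-F(\bar u)=F(\beta+\rho)+F(\bar u)F(\beta+\rho)
\]
then shows that $\bv^{j-1}+\boldsymbol\rho^j$ solves \eqref{eq:vj}. So $\boldsymbol\rho^j=\bv^j-\bv^{j-1}$, which is $O(\eps)$ and hence less than $\delta/2$. By continuity the cutoff is never active, and $\bv^j=\bv^{j-1}+\boldsymbol\rho^j$ for all $t\ge0$.

We claim that $\hat\bu=\bu^*+\sum_j(\bar\bu^j-\bu^{j,0})+\bv^m$ solves \eqref{eq:ham}. The first equation is linear, and it follows from \eqref{eq:vj}. The time derivative of the second component is the gradient of
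\[
\Theta(u^{1,0},\dots,u^{m,0})+\sum_lF(\bar u^l)e^{v^l}+F(v^m)+J .
\]
Since $J=\tilde J$ and $\sum_{j>l}\rho^j=v^m-v^l$, this equals $F(v^m)+e^{v^m}F(\varpi+\sum_l\bar u^l)=F(\hat u)$. This proves the claim. As $\hat\bu(0)=\bu(0)$, uniqueness in $\bu^*+\ell^2$ gives $\bu=\hat\bu$, that is, $\bv=\bv^m$.

The bounds on $\gamma^j$ are part of the definition of $\cK^j(\lambda_j)$. The bound and the decay of $\bv$ follow from Lemma \ref{lem:rad}. On the initial interval $[-t_*,0]$, the bound follows from Gronwall's inequality and \eqref{eq:flat}. Finally,
\[
|\bar u^j_x-U^j(t-\tau^j_x)|\lesssim|(\nabla\gamma^j)_x|\,e^{-b|t-\tau^j_x|}.
\]
This tends to zero uniformly in $x$ as $t\to\infty$, because $\nabla\gamma^j\in\ell^6(\Z^d)$. Together with \eqref{eq:res}, this gives \eqref{eq:conv}.
\end{proof}

\section{Appendix: Oblique plane waves}

\begin{proof}[Proof of Lemma \ref{lem:plane}]
Let $\Lambda_\sigma(s)=d^{-1}\sum_k\max(\sigma_k-|s|,0)$. Equation \eqref{eq:prof} is the derivative of
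\[
U_\sigma=\Lambda_\sigma*F(U_\sigma),
\]
and $U$ solves this equation for $\sigma=\sigma_0$. Let $\mathcal C^k$ be the space of even $C^k$ functions whose derivatives of order at most $k$ are $O(e^{-S|s|})$. The right side is a $C^1$ function of $(\sigma,U_\sigma)\in\R^d\times\mathcal C^0$ near $(\sigma_0,U)$.

Convolution with $\Lambda_{\sigma_0}$ has norm at most
\[
\int\Lambda_{\sigma_0}(s)e^{Ss}ds=\frac{4\sinh^2(\kappa/2)}{S^2}<1
\]
on $\mathcal C^0$, and $\rho\mapsto\Lambda_{\sigma_0}*(f\rho)$ is compact. So $\rho\mapsto\rho-\Lambda_{\sigma_0}*((1+f)\rho)$ is Fredholm of index zero. If $\rho$ lies in its kernel, then $(\rho,\int_{-\infty}^s(1+f)\rho)$ lies in the kernel of $\cL(\theta_0)$. By Lemma \ref{lem:resolvent}, whose proof involves only the explicit soliton, $\rho$ is a multiple of the odd function $U'$. Hence $\rho=0$, and the implicit function theorem gives a $C^1$ family $U_\sigma\in\mathcal C^0$.

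Convolution with $\Lambda_\sigma$ gains two derivatives. So $U_\sigma$ lies in every $\mathcal C^k$, and the operator $\rho\mapsto\rho-\Lambda_\sigma*(e^{U_\sigma}\rho)$ is invertible on every $\mathcal C^k$. Each $\sigma$-derivative of the convolution loses only finitely many derivatives in $s$. Smoothness in $\sigma$, with values in every $\mathcal C^k$, now follows by induction from
\[
\partial_\sigma U_\sigma-\Lambda_\sigma*(e^{U_\sigma}\partial_\sigma U_\sigma)=(\partial_\sigma\Lambda_\sigma)*F(U_\sigma).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHW} G.N. Benes, A. Hoffman and C.E. Wayne, Asymptotic stability of the Toda $m$-soliton, \emph{J. Math. Anal. Appl.} 386 (2012); arXiv:1010.5775.

\bibitem{CH} F. Chen and M. Herrmann, KdV-like solitary waves in two-dimensional FPU-lattices, \emph{Discrete Contin. Dyn. Syst.} 38 (2018).

\bibitem{CKBR} C. Chong, P.G. Kevrekidis, G. Biondini and W. Reichel, Traveling and dispersive shock waves in a two-dimensional Fermi--Pasta--Ulam--Tsingou lattice, arXiv:2606.30353.

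\bibitem{FM} G. Friesecke and K. Matthies, Geometric solitary waves in a 2D mass-spring lattice, \emph{Discrete Contin. Dyn. Syst. Ser. B} 3 (2003).

\bibitem{FP} G. Friesecke and R.L. Pego, Solitary waves on FPU lattices I--IV, \emph{Nonlinearity} 12 (1999), 15 (2002), 17 (2004).

\bibitem{HP} N. Hristov and D.E. Pelinovsky, Justification of the KP-II approximation in dynamics of two-dimensional FPU systems, \emph{Z. Angew. Math. Phys.} 73 (2022).

\bibitem{MM} Y. Martel and F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, \emph{Arch. Ration. Mech. Anal.} 157 (2001).

\bibitem{M09} T. Mizumachi, Asymptotic stability of lattice solitons in the energy space, \emph{Comm. Math. Phys.} 288 (2009).

\bibitem{M13} T. Mizumachi, Asymptotic stability of $N$-solitary waves of the FPU lattices, \emph{Arch. Ration. Mech. Anal.} 207 (2013).

\bibitem{M15} T. Mizumachi, Stability of line solitons for the KP-II equation in $\R^2$, \emph{Mem. Amer. Math. Soc.} 238 (2015).

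\bibitem{M25} T. Mizumachi, Transverse linear stability of line solitons for 2D Toda, arXiv:2505.06768.

\bibitem{MP} T. Mizumachi and R.L. Pego, Asymptotic stability of Toda lattice solitons, \emph{Nonlinearity} 21 (2008).

\bibitem{MS} T. Mizumachi and Y. Shimabukuro, Stability of Benney--Luke line solitary waves in 2 dimensions, \emph{SIAM J. Math. Anal.} 52 (2020).

\bibitem{OPS} L.A. Ostrovskii, V.V. Papko and Yu.A. Stepanyants, Solitons and nonlinear resonance in two-dimensional lattices, \emph{Sov. Phys. JETP} 51 (1980).

\bibitem{PW} R.L. Pego and M.I. Weinstein, Asymptotic stability of solitary waves, \emph{Comm. Math. Phys.} 164 (1994).

\bibitem{Toda} M. Toda, \emph{Theory of Nonlinear Lattices}, 2nd ed., Springer, 1989.

\bibitem{Y} Y. Yamazaki, Linear asymptotic stability of line solitary waves in two-dimensional Fermi--Pasta--Ulam lattices, arXiv:2612.03489.

\end{thebibliography}

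\end{document}
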